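\documentclass{article}
\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{hyperref}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{theorem}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Qb}{\overline{\mathbb{Q}}_p}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Hecke Eigensystems $(\mathrm{mod}\ p)$ on Arbitrary Shimura Varieties and Algebraic Modular Forms}
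\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Serre's 1987 letter to Tate (\cite{Se}) shows that the Hecke eigensystems of elliptic modular forms $(\mathrm{mod}\ p)$ can be read off from a finite set, namely a double coset space for the quaternion algebra ramified at $p$ and $\infty$. In \cite{Gr}, B. Gross made functions on such sets the basis of his theory of algebraic modular forms.

Serre's theorem was extended to Siegel modular forms by A. Ghitza (\cite{Gh}), and to unitary groups at inert primes by D. Reduzzi (\cite{Re}). Reduzzi records Gross's general expectation: the $(\mathrm{mod}\ p)$ eigensystems of a reductive group $G$ should be those of the algebraic modular forms on an inner form $I$ that is compact modulo center at infinity. Building on work of W. Goldring and J.-S. Koskivirta (\cite{GK}), Y. Terakado and C.-F. Yu proved this for Shimura varieties of Hodge type at good primes (\cite{TY}). For $GL_2$, S. Howe obtained a $p$-adic version (\cite{Ho}). These proofs restrict modular forms to a finite Hecke-stable subset of the special fiber, so they depend on a good integral model.

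The Betti cohomology of a Shimura variety is a second source of eigensystems, and it includes torsion classes. For Hodge type, P. Scholze proved that all of these eigensystems lift to cusp forms in characteristic zero (\cite{Sc15}). His proof needs the variety to be perfectoid at infinite level. Perfectoidness is known for pre-abelian type (\cite{HJ}), and recent preprints establish it for exceptional types under restrictions on $p$ (\cite{Pa}, \cite{CS}). For an arbitrary datum and an arbitrary prime one has the vanishing theorems of J. E. Rodr\'{\i}guez Camargo, T. He, and K.-W. Lan and L. Pan (\cite{RC}, \cite{He}, \cite{LP}).

In this paper we prove both the lifting theorem and the correspondence expected by Gross for Shimura varieties of every type, compact or not, at every prime $p$. In particular the result covers the types $E_6$ and $E_7$, the primes of bad reduction, and $p=2$.

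Here is the notation needed for the statement. Let $(G,\mathcal{D})$ be a Shimura datum of dimension $d\geq 1$. As in Gross's theory, we assume that the maximal $\R$-split central torus of $G$ is $\Q$-split; this holds for all adjoint data and all data of Hodge type. Let $I$ be any inner form of $G$ that is compact modulo center at infinity and isomorphic to $G$ away from $p$ and $\infty$. Fix a neat level $K^p\subset G(\A_f^p)=I(\A_f^p)$ and open pro-$p$ subgroups $K_p\subset G(\Q_p)$ and $U_p\subset I(\Q_p)$. Let $X_K$ be the Shimura variety of level $K=K^pK_p$, let $\T$ be the spherical Hecke algebra over $\Z_p$, and set:
\begin{equation*}
M^{\alg}:=\{f:I(\Q)\backslash I(\A_f)/K^pU_p\rightarrow \F_p\}.
\end{equation*}

\begin{theorem}
\label{main}For a maximal ideal $\m$ of $\T$ containing $p$, the following are equivalent:

\begin{description}
\item[(a)] $\m$ occurs in $H^i(X_K,\F_p)$ for some $i$;

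\item[(b)] $\m$ occurs in $H^d(X_K,\F_p)$;

\item[(c)] $\m$ is the reduction of the eigensystem of a holomorphic automorphic form in characteristic zero, of tame level $K^p$ and any weight;

\item[(d)] $\m$ is the reduction of the eigensystem of a holomorphic cusp form in characteristic zero, of tame level $K^p$, whose weight is a power of the canonical bundle;

\item[(e)] $\m$ occurs in $M^{\alg}$.
\end{description}

\noindent Moreover, for every such $\m$:
\begin{equation}
\frac{\sum_i(-1)^i\dim H^i(X_K,\F_p)_{\m}}{\sum_i(-1)^i\dim H^i(X_K,\F_p)}=\frac{\dim M^{\alg}_{\m}}{\dim M^{\alg}}.  \label{proportion}
\end{equation}
\end{theorem}

Thus the cohomology localized at $\m$ is either zero or has non-zero Euler characteristic. The lifting statement also holds modulo $p^n$ (Theorem \ref{lifting}).

The proof uses neither a canonical integral model nor the perfectoidness of the tower. It has four steps.

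First, we approximate powers of the Hodge-Tate periods by classical automorphic forms $\sigma_0,\dots,\sigma_d$, which have no common zero and are Hecke invariant modulo $p$ (Proposition \ref{hasse}). The idea of using Hodge-Tate periods in place of Hasse invariants is Scholze's; cf. also \cite{PS}. We obtain the approximation from a semiampleness theorem of J. Witaszek.

Second, the Koszul complex of the $\sigma_i$ expresses Betti cohomology through negative powers of the canonical bundle. At infinite level the cohomology of these powers lies in degree $d$. The lower bound is B. Bhatt's Kodaira vanishing theorem, whose application to Shimura varieties is due to Lan and Pan. The upper bound comes from He's theorem on the residue fields of the tower. Concentration in one degree removes the torsion and gives the lift.

Third, we restrict forms to the fiber of $(\sigma_0:\dots:\sigma_d)$ over the Gauss point of $\mathbb{P}^d$. This finite Hecke-stable set takes the place of the superspecial locus. It shows that a single eigenform is congruent to so many cusp forms of higher weight that the boundary cannot cancel them in the Euler characteristic (Proposition \ref{positive}).

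Finally, we prove (\ref{proportion}) by comparing trace formulas. We use an Euler-Poincar\'{e} function at $p$, following Kottwitz (\cite{Ko88}) and Clozel-Labesse (\cite{La99}, Appendix A).

As applications we obtain a $(\mathrm{mod}\ p)$ Jacquet-Langlands correspondence between Shimura varieties (Corollary \ref{JL}), and the bound
\begin{equation*}
\mathcal{N}\in O(p^{\dim B})
\end{equation*}
for the number of eigensystems of fixed tame level, where $B$ is a Borel subgroup of $G$ (Theorem \ref{count}). We do not treat groups whose symmetric space is not Hermitian, and we do not construct Galois representations. Theorem \ref{main} reduces their construction, for torsion classes on $X_K$, to the case of algebraic modular forms.

\bigskip

Section 2 contains the definitions and an elementary lemma on Euler characteristics. Section 3 states the results of $p$-adic geometry that we quote, and constructs the forms $\sigma_i$. Torsion classes are lifted in Section 4. Section 5 carries out the last two steps, proves the main theorem and counts the eigensystems.

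\section{Shimura varieties and modular forms}

\subsection{Basic definitions}

We keep the notation of the introduction. Fix an isomorphism $\mathbb{C}\simeq\Qb$ and view the varieties $X_K$ over $\Qb$. Let $C$ be the completion of $\Qb$. By our assumption on the center, $X_{K'}\rightarrow X_K$ is an \'{e}tale cover with group $K/K'$ when $K$ is neat and $K'$ is normal in $K$. We write $H^i(X_{K^p},\cdot)$ for the direct limit of the groups $H^i(X_{K^pK_p},\cdot)$ over $K_p$.

Let $S$ be a finite set of primes containing $p$, such that $K^p=K^p_SK^S$ with $K^S$ a product of hyperspecial subgroups. The Hecke algebra is the commutative ring $\T=\Z_p[K^S\backslash G(\A_f^S)/K^S]$. An element $T=\sum a_ig_iK^S$ acts on a class or a form $x$ in such a way that, after pull-back to a small enough level:
\begin{equation}
Tx=\sum a_i\,g_i^{\ast}x.  \label{hecke}
\end{equation}
The map $g\mapsto g^{-1}$ induces an involution $T\mapsto T^{\vee}$ of $\T$, and hence an involution $\m\mapsto\m^{\vee}$ on maximal ideals.

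If $\T$ acts on a module $H$ through a finite $\Z_p$-algebra, then $H=\bigoplus H_{\m}$. We say that $\m$ \textit{occurs} in $H$ if $H_{\m}\neq 0$, or equivalently if $\m$ contains the annihilator of $H$. When $H$ is a vector space over $\Qb$ or $C$, this means that $H$ contains an eigenvector whose eigensystem reduces to $\m$.

\subsection{Automorphic forms}

Let $j:X_K\hookrightarrow X_K^{\ast}$ be the minimal compactification. Fix an open pro-$p$ subgroup $K_p^0\subset G(\Q_p)$ and a smooth projective toroidal compactification of $X_{K^pK_p^0}$. For $K=K^pK_p$ with $K_p\subset K_p^0$, let $Y_K$ be its normalization in $X_K$. This is a toroidal compactification, not necessarily smooth. We denote its boundary by $D$, and the inclusion of $X_K$ again by $j$. The line bundle $\omega=\Omega^d(\log D)$ is the pull-back of an ample line bundle on $X_K^{\ast}$, also denoted $\omega$ (\cite{Mu}, 3.4).

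Let $M$ be the centralizer of a Hodge cocharacter. Choose the positive roots of $G$ so that those outside $M$ are the $d$ roots occurring in $\operatorname{Fil}^1\operatorname{Lie}G$, and let $\delta$ be the sum of these $d$ roots. Then $\langle\delta,\alpha^{\vee}\rangle$ is zero for the roots of $M$ and positive for the other positive roots.

An $M$-dominant weight $\nu$ defines an automorphic vector bundle, whose canonical extension to $Y_K$ we call $\cE_{\nu}$. We have $\cE_{\nu+k\delta}=\cE_{\nu}\otimes\omega^k$. A \textit{holomorphic automorphic form} of weight $\nu$ is a section of $\cE_{\nu}$, and a \textit{cusp form} is a section of $\cE_{\nu}(-D)$. These spaces do not depend on the toroidal compactification. We put:
\begin{equation*}
S_k(K):=H^0(Y_K,\omega^k(-D)).
\end{equation*}

If $\lambda$ is $G$-dominant, let $V_{\lambda}$ denote the irreducible representation of highest weight $\lambda$, and also the associated local system. Then $\cE_{\lambda}$ is the smallest non-zero step of the Hodge filtration of the corresponding flat bundle. The degeneration of the Hodge-de Rham spectral sequence (cf. \cite{HZ}, \cite{DLLZ2}) gives a Hecke-equivariant injection:
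\begin{equation}
H^0(Y_K,\cE_{\lambda}\otimes\omega(-D))\hookrightarrow H^d(X_K,V_{\lambda}).  \label{hodge}
\end{equation}

\subsection{Algebraic modular forms}

The group $I$ is given by a class in $H^1(\Q,G^{\ad})$ that is trivial at all primes $\ell\neq p$ and defines the compact form at infinity. Such a class exists: the compact form is inner because it comes from a Cartan involution $h(\sqrt{-1})$, and there is no global obstruction because the class at $p$ is left free (\cite{Ko86}, 2.6). We identify $I(\A_f^p)$ with $G(\A_f^p)$ by trivializing the class away from $p$ and $\infty$.

The set $I(\Q)\backslash I(\A_f)/K^pU_p$ is finite (\cite{Gr}), and as the level varies these sets form a tower of covering spaces, just as the $X_K$ do. For the perfect pairing $\sum_xf(x)f'(x)$ on $M^{\alg}$, the adjoint of $T$ is $T^{\vee}$. Therefore:
\begin{equation}
\m\text{ occurs in }M^{\alg}\iff\m^{\vee}\text{ occurs in }M^{\alg}.  \label{selfdual}
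\end{equation}

\subsection{Localized Euler characteristics}

Set $\chi_K(\m):=\sum_i(-1)^i\dim H^i(X_K,\F_p)_{\m}$. An element $g\in G(\Q_p)$ is \textit{topologically unipotent} if $g^{p^n}\rightarrow 1$. This says that the eigenvalues of $g$ in a faithful representation are congruent to $1$. The condition is open and closed, and it depends only on the geometric conjugacy class of $g$.

\begin{lemma}
\label{euler}Let $K=K^pK_p$ with $K_p$ pro-$p$.

\begin{enumerate}
\item Let $V$ be a continuous finite dimensional representation of $K_p$ over a finite extension of $\Q_p$. Then $\sum_i(-1)^i\dim H^i(X_K,V)_{\m}=\dim V\cdot\chi_K(\m)$. If $\m$ occurs in $H^i(X_K,V)$, it occurs in $H^i(X_K,\F_p)$.

\item The number $\vol(K_p)\chi_K(\m)$ does not depend on $K_p$.

\item If $\varphi\in C_c^{\infty}(G(\Q_p))$ is supported on topologically unipotent elements, then:
\begin{equation*}
\sum\nolimits_i(-1)^i\tr\left(\varphi\mid H^i(X_{K^p},\Qb)_{\m}\right)=\varphi(1)\vol(K_p)\chi_K(\m).
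\end{equation*}
\end{enumerate}

\noindent The same statements hold for $I$, with $\dim M^{\alg}_{\m}$ in place of $\chi_K(\m)$.
\end{lemma}

\textbf{Proof.} Choose a stable lattice $V^{\circ}\subset V$ and a uniformizer $\varpi$. The long exact sequence for multiplication by $\varpi$ shows that $V$ and $V^{\circ}/\varpi$ have the same localized Euler characteristic, and that $H^i(X_K,V^{\circ})_{\m}/\varpi$ injects into $H^i(X_K,V^{\circ}/\varpi)_{\m}$. Since $K_p$ is pro-$p$, the module $V^{\circ}/\varpi$ is a successive extension of trivial ones. This proves (1). Applied to permutation representations, (1) shows that $\chi_K(\m)$ is multiplied by the index when $K_p$ shrinks, which is (2).

Every topologically unipotent element lies in an open pro-$p$ subgroup. By a partition of unity and (2), we may assume in (3) that $\varphi$ is a function on $K_p/K_p'$, for an open normal subgroup $K_p'$. By (1), the virtual representation $\sum(-1)^iH^i(X_{K^pK_p'},\Qb)_{\m}$ of $K_p/K_p'$ is $\chi_K(\m)$ times the regular representation. This gives the formula. The proof for $I$ is identical. $\blacksquare$

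\section{The $p$-adic geometry of the tower}

For a variety $Z$ over $\Qb$ or $C$, we write $Z^{\ad}$ for the associated adic space over $C$. Cohomology of $Z^{\ad}$ is \'{e}tale cohomology, and cohomology of $|Z^{\ad}|$ is sheaf cohomology on the underlying topological space. Complexes such as $Rj_{\ast}F$ are formed algebraically and then pulled back to $Z^{\ad}$. An $\cO_C$-module is \textit{almost zero} if it is killed by the maximal ideal of $\cO_C$.

\subsection{Cohomology of the sheaf $\cO^+/p^n$}

We quote three theorems. The first is \cite{Sc13}, Theorem 3.13, extended from $\F_p$ to $\Z/p^n$ by d\'{e}vissage.

\begin{theorem}
\label{primitive}\textbf{(Faltings, Scholze)} Let $f:Z'\rightarrow Z$ be a proper morphism of varieties over $C$, and let $F$ be a bounded constructible complex of $\Z/p^n$-modules on $Z'$. Then $Rf_{\ast}F\otimes\cO^+\rightarrow Rf^{\ad}_{\ast}(F\otimes\cO^+)$ is an almost isomorphism.
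\end{theorem}

For the second, cf. Theorem 2.1.1 and Corollary 2.1.2 of the preprint \cite{LP}.

\begin{theorem}
\label{bhatt}\textbf{(Bhatt)} Let $\mathfrak{X}$ be a flat projective $\cO_C$-scheme of relative dimension $d$ with an ample line bundle, and let $L^+$ be the induced invertible $\cO^+$-module on $\mathfrak{X}_C^{\ad}$. Let $j:U\hookrightarrow\mathfrak{X}_C$ be a smooth dense open subscheme, and $F$ a local system of finite $\Z/p^n$-modules on $U$. Then $H^i(\mathfrak{X}_C^{\ad},Rj_{\ast}F\otimes(L^+)^{-1})$ is almost zero for $i<d$.
\end{theorem}

The third is proved in \cite{He}; cf. Theorem 11.3 and Remark 11.4 there.

\begin{theorem}
\label{he}\textbf{(He)} Let $y$ be a point of the scheme $\varprojlim_{K_p}Y_{K^pK_p}$.

\begin{enumerate}
\item The completion of the residue field of $y$, for any rank one valuation extending that of $\Qb$, is a perfectoid field.

\item Suitable local equations of the branches of the boundary of $Y_{K^pK_p^0}$ have compatible systems of $p$-power roots in the strict henselization at $y$.
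\end{enumerate}
\end{theorem}

We need the following form of the comparison with analytic cohomology that He derives from this.

\begin{corollary}
\label{analytic}Let $U\subset Y_K^{\ad}$ be a quasi-compact open subset, and let $L^+$ be an invertible $\cO^+$-module on $|U|$. Denote by $U_{K_p'}$ the preimage of $U$ at level $K^pK_p'$. Then both maps
\begin{equation*}
\varinjlim H^i(|U_{K_p'}|,L^+/p^n)\rightarrow\varinjlim H^i(U_{K_p'},L^+/p^n)\rightarrow\varinjlim H^i(U_{K_p'},Rj_{\ast}\Z/p^n\otimes L^+)
\end{equation*}
are almost isomorphisms.
\end{corollary}

\textbf{Proof.} The first assertion can be checked on stalks on the spectral space $\varprojlim|U_{K_p'}|$, so we may take $L^+=\cO^+$. Let $(k,k^+)$ be the completed union of the residue fields at a point of this space. The limit of the stalks of the higher direct images from the \'{e}tale sites is $H^i(\operatorname{Spa}(k,k^+),\cO^+/p^n)$. The field $k$ is perfectoid by Theorem \ref{he}(1). Hence this group is almost $k^+/p^n$ for $i=0$ and almost zero for $i>0$.

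By Abhyankar's lemma, a stalk of $Rj_{\ast}\Z/p^n$ on $\varprojlim Y_K$ is the cohomology of a closed subgroup of some $\widehat{\Z}(1)^r$. By Theorem \ref{he}(2) this subgroup has trivial pro-$p$ part. Therefore, for $i>0$, the constructible sheaf $R^ij_{\ast}\Z/p^n$ at any given level maps to zero at some deeper level. Since $j_{\ast}\Z/p^n=\Z/p^n$ by normality, the second map is an isomorphism. $\blacksquare$

\subsection{Hodge-Tate sections}

View $Y_{\infty}=\varprojlim Y_K^{\ad}$ as an object of the pro-Kummer \'{e}tale site of \cite{DLLZ1}, and trivialize the Tate twists over $C$. The local system $V_{\lambda}$ becomes constant on $Y_{\infty}$. By \cite{DLLZ2} it is de Rham, and its associated filtered connection is the automorphic one. The last graded piece of its Hodge-Tate filtration then gives the following (cf. \cite{RC}, Sections 2.2 and 4).

\begin{theorem}
\label{HT}For every dominant $\lambda$ there is a $K_p^0$-equivariant surjection $V_{\lambda}\otimes\widehat{\cO}\rightarrow\cE_{\lambda}\otimes\widehat{\cO}$ on $Y_{\infty}$. Away from the boundary it commutes with the action of $G(\A_f^p)$ on the system of all tame levels, where $G(\A_f^p)$ acts trivially on $V_{\lambda}$.
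\end{theorem}

Choose a basis of a $K_p^0$-stable lattice in $V_{\lambda}$. We call the images of the basis vectors the \textit{Hodge-Tate sections} of $\cE_{\lambda}$. At each rank one point of $Y_{\infty}$ they span the unit ball of a norm $|\cdot|$ on the fiber of $\cE_{\lambda}$. This norm descends to finite level, and away from the boundary it is $G(\A_f^p)$-invariant.

In particular $\omega=\cE_{\delta}$ is normed. We give tensor products and duals the induced norms. Any $\cE_{\nu}$ can be written as $\cE_{\nu+a\delta}\otimes\omega^{-a}$ with $\nu+a\delta$ dominant, so it also receives an invariant norm.

\begin{lemma}
\label{approx}Let $t$ be a Hodge-Tate section of $\cE_{\lambda}$. If $K_p$ is small enough, there are a finite affinoid cover $\{U_a\}$ of $Y_K^{\ad}$ and sections $t_a\in\cE_{\lambda}(U_a)$ such that $|t_a-t|\leq|p|$ at all rank one points above $U_a$. These data can be defined over a finite extension of $\Q_p$.
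\end{lemma}

\textbf{Proof.} We work over an affinoid $U$ that trivializes $\cE_{\lambda}$. By quasi-compactness, our norm is comparable to the norm given by the trivialization. It is therefore enough to approximate a function $h\in\widehat{\cO}^+$ on the preimage of $U$ in $Y_{\infty}$ to any given precision.

The sheaf $\widehat{\cO}^+/p^n$ is the pull-back of the \'{e}tale sheaf $\cO^+/p^n$ (\cite{DLLZ1}, Sections 4.5 and 5.4). Hence $h$ defines an element of $\varinjlim H^0(U_{K_p'},\cO^+/p^n)$. By Corollary \ref{analytic}, $ph$ agrees modulo $p^n$ with a section of $\cO^+$, locally on some $|U_{K_p'}|$. This gives the approximation. The last assertion holds because $\Qb$ is dense in $C$. $\blacksquare$

\subsection{Classical forms that are Hecke invariant modulo $p$}

We use the following case of \cite{Wi}, Theorem 1.2.

\begin{theorem}
\label{witaszek}\textbf{(Witaszek)} Let $E/\Q_p$ be a finite extension. A line bundle on a proper $\cO_E$-scheme is semiample if its restrictions to the generic fiber and to the special fiber are semiample.
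\end{theorem}

\begin{proposition}
\label{hasse}If $K_p$ is small enough, there are an integer $N\geq 1$ and sections $\sigma_0,\dots,\sigma_d\in H^0(X_K^{\ast},\omega^N)$ such that:

\begin{enumerate}
\item $\max_i|\sigma_i|=1$ at every rank one point of $Y_K^{\ad}$; in particular $\phi=(\sigma_0:\dots:\sigma_d)$ is a finite morphism $X_K^{\ast}\rightarrow\mathbb{P}^d$;

\item for all $g\in G(\A_f^p)$ we have $|g^{\ast}\sigma_i-\sigma_i|\leq|p|$ at every rank one point of $X^{\ad}_{K\cap gKg^{-1}}$.
\end{enumerate}
\end{proposition}

\textbf{Proof.} Let $s_1,\dots,s_r$ be the Hodge-Tate sections of $\omega$. Lemma \ref{approx} gives approximations $s_{a,i}$ on a common cover $\{U_a\}$, over a finite extension $E$ of $\Q_p$. After refining the cover, we may assume that for each $a$ some $s_{a,i(a)}$ has norm $1$ on all of $U_a$.

By Raynaud's theory, $Y_K$ has a flat projective model $\mathfrak{Y}$ over $\cO_E$ for which each $U_a$ is the generic fiber of a formal open subscheme. We may take $\mathfrak{Y}$ normal, so that the functions on a formal open subscheme are exactly the analytic functions bounded by $1$. The generators $s_{a,i(a)}$ then define a line bundle $\mathfrak{w}$ on $\mathfrak{Y}$ extending $\omega$; it is algebraic by formal GAGA. For each $i$ the $s_{a,i}$ glue to a section $\overline{s}_i$ of $\mathfrak{w}/p$, and these sections generate $\mathfrak{w}/p$.

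Thus $\mathfrak{w}$ is semiample on both fibers, and hence semiample by Theorem \ref{witaszek}. We obtain a morphism $f:\mathfrak{Y}\rightarrow\mathfrak{X}$ to a flat projective $\cO_E$-scheme, with $f_{\ast}\cO=\cO$, and an ample line bundle $\mathfrak{L}$ on $\mathfrak{X}$ such that $f^{\ast}\mathfrak{L}=\mathfrak{w}^e$ for some $e\geq 1$.

Let $\partial_n:f_{\ast}(\cO/p^n)\rightarrow R^1f_{\ast}\cO$ be the connecting map. Its kernel is $\cO_{\mathfrak{X}}/p^n$ and its image is torsion. Choose $b$ such that $p^b$ kills the $p$-power torsion of the coherent sheaf $R^1f_{\ast}\cO$. If a local section $u$ of $f_{\ast}(\cO/p)$ lifts to a section $u'$ of $f_{\ast}(\cO/p^{b+1})$, then $\partial_1u=p^b\partial_{b+1}u'=0$. Now the $p^b$-th power of a section modulo $p$ is well defined modulo $p^{b+1}$. Therefore:
\begin{equation*}
\overline{s}_i^{\,ep^b}\in H^0(\mathfrak{X},\mathfrak{L}^{p^b}/p).
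\end{equation*}
By Serre vanishing, a further power $\overline{s}_i^{\,N}$ lifts to a section of $\mathfrak{L}^{N/e}$ over $\mathfrak{X}$.

These lifts generate $\mathfrak{L}^{N/e}$, and the special fiber of $\mathfrak{X}$ has dimension $d$. After enlarging $E$, we can therefore find $d+1$ linear combinations $\sigma_0,\dots,\sigma_d$ of the lifts, with coefficients in $\cO_E$, that still generate. They lie in $H^0(Y_K,\omega^N)=H^0(X_K^{\ast},\omega^N)$ and satisfy (1). Each $\sigma_i$ is within $|p|$ of the corresponding combination of $s_1^N,\dots,s_r^N$. That combination is $G(\A_f^p)$-invariant by Theorem \ref{HT}, which gives (2). $\blacksquare$

\section{Lifting torsion classes}

In this section we prove:

\begin{theorem}
\label{lifting}Let $x\in H^i(X_{K^p},\Z/p^n)$. There are a weight $k$ and a level $K=K^pK_p$ with the following property: if $T\in\T$ and $T^{\vee}$ annihilates $S_k(K)$, then $Tx=0$.
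\end{theorem}

\subsection{The settings}

Take $K_p$ small enough for Proposition \ref{hasse}. Replace $\sigma_i$ by $\sigma_i^{p^n}$ and $N$ by $Np^n$, so that $|g^{\ast}\sigma_i-\sigma_i|\leq|p|^n$. Let $L^+\subset\omega^N$ be the invertible $\cO^+$-module on $X_K^{\ast,\ad}$ generated by the $\sigma_i$. We use the same symbol for its pull-backs.

On a reduced affinoid, a function that is bounded by $1$ outside a nowhere dense analytic subset lies in $\cO^+$. Hence, on the whole minimal compactification:
\begin{equation}
g^{\ast}L^+=L^+,\qquad g^{\ast}\sigma_i\equiv\sigma_i\pmod{p^nL^+}.  \label{congruence}
\end{equation}

For an open subgroup $K'\subset K$, possibly of smaller tame level, and integers $a\geq 0$ and $r\geq 1$, put:
\begin{equation*}
A^i_{K'}(a,r):=H^i\left(X_{K'}^{\ast,\ad},\,Rj_{\ast}\Z/p^r\otimes(L^+)^{-a}\right),\qquad A^i(a):=\varinjlim_{K_p}A^i_{K^pK_p}(a,n).
\end{equation*}
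We regard these groups as almost $\cO_C$-modules. Theorem \ref{primitive} has three consequences for them.

\begin{itemize}
\item We have $A^i(0)=H^i(X_{K^p},\Z/p^n)\otimes\cO_C$.

\item The group $A^i_{K'}(a,r)$ can be computed on any compactification $Z$ of $X_{K'}$ that dominates $X^{\ast}_{K'}$. This gives a map $H^i(|Z^{\ad}|,(L^+)^{-a})\rightarrow A^i_{K'}(a,r)$, compatible with pull-backs.

\item If $\pi:X_{K'}\rightarrow X_K$ is the projection, then $A^i_{K'}(a,r)$ is also the cohomology on $X_K^{\ast,\ad}$ of $Rj_{\ast}\pi_{\ast}\Z/p^r\otimes(L^+)^{-a}$. The maps $\Z/p^r\rightarrow\pi_{\ast}\Z/p^r\rightarrow\Z/p^r$ thus define pull-back and trace maps.
\end{itemize}

By the last point and (\ref{congruence}), each $T\in\T$ acts on $A^i_K(a,r)$ through the usual correspondences. This action satisfies (\ref{hecke}), and for $a=0$ it is the action on Betti cohomology.

\subsection{Negative powers of the canonical bundle}

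\begin{lemma}
\label{concentration}Let $a\geq 1$. The following statements hold in the almost sense.

\begin{enumerate}
\item $A^i_{K'}(a,r)=0$ for $i<d$, and the pull-back $A^d_K(a,r)\rightarrow A^d_{K'}(a,r)$ is injective.

\item A class in $H^d(|Z^{\ad}|,(L^+)^{-a})$ that is killed by a power of $p$ has image zero in $A^d_{K'}(a,n)$.

\item $A^i(a)=0$ for $i\neq d$, and $A^d(a)$ is the union over $K_p$ of the images of the groups $H^d(|Y_K^{\ad}|,(L^+)^{-a})$.
\end{enumerate}
\end{lemma}

\textbf{Proof.} Normalize $\mathbb{P}^d_{\cO_E}$ in $X_{K'}^{\ast}$, for a large finite extension $E$ of $\Q_p$, and extend scalars to $\cO_C$. This is a flat projective model on which $\cO(a)$ is ample and induces $(L^+)^a$. Theorem \ref{bhatt} with $F=\Z/p^r$ gives the vanishing in (1). At level $K$, with $F$ the cokernel of $\Z/p^r\rightarrow\pi_{\ast}\Z/p^r$, it gives the injectivity.

The map $A^d_{K'}(a,n)\rightarrow A^d_{K'}(a,n+r)$ induced by multiplication by $p^r$ is injective, since $A^{d-1}_{K'}(a,r)=0$. It sends the image of a class $z$ to the image of $p^rz$. This proves (2).

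By Corollary \ref{analytic}, $A^i(a)=\varinjlim H^i(|Y_K^{\ad}|,(L^+)^{-a}/p^n)$. The spectral space $|Y_K^{\ad}|$ has dimension $d$, hence cohomological dimension at most $d$. So these groups vanish for $i>d$, and in degree $d$ they are quotients of $H^d(|Y_K^{\ad}|,(L^+)^{-a})$. Together with (1), this proves (3). $\blacksquare$

\begin{lemma}
\label{kill}Let $a\geq 1$, and suppose that $T^{\vee}$ annihilates $S_{aN+1}(K)$. Then $T$ almost annihilates the image of $H^d(|Y_K^{\ad}|,(L^+)^{-a})$ in $A^d_K(a,n)$.
\end{lemma}

\textbf{Proof.} Write $T=\sum a_ig_iK^S$, and let $z\in H^d(|Y_K^{\ad}|,(L^+)^{-a})$. Pull $z$ back to a smooth projective toroidal refinement $Y$ of $Y_K$. Choose a level $K'$ and a smooth projective toroidal compactification $Z$ of $X_{K'}$ such that the projection and all the $g_i$ extend to morphisms $Z\rightarrow Y$. Put:
\begin{equation*}
z':=\sum a_i\,g_i^{\ast}z\in H^d(|Z^{\ad}|,(L^+)^{-a}).
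\end{equation*}

After inverting $p$, this group becomes $H^d(Z_C,\omega^{-aN})$, which is dual to $S_{aN+1}(K')\otimes C$. Under Serre duality, the transpose of $\sum a_ig_i^{\ast}$ is the trace $S_{aN+1}(K')\rightarrow S_{aN+1}(K)$ followed by $T^{\vee}$. This is zero, so $z'$ is killed by a power of $p$.

By Lemma \ref{concentration}(2), the image of $z'$ in $A^d_{K'}(a,n)$ is almost zero. By (\ref{hecke}), this image is the pull-back of $T$ applied to the image of $z$. We conclude by the injectivity in Lemma \ref{concentration}(1). $\blacksquare$

\subsection{The Koszul complex}

\textbf{Proof of Theorem \ref{lifting}.} Since the $\sigma_i$ generate $L^+$, their Koszul complex
\begin{equation*}
0\rightarrow(L^+)^{-d-1}\rightarrow\cdots\rightarrow\left((L^+)^{-a}\right)^{\oplus\binom{d+1}{a}}\rightarrow\cdots\rightarrow\left((L^+)^{-1}\right)^{\oplus(d+1)}\rightarrow\cO^+\rightarrow 0
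\end{equation*}
is exact and locally split. Tensor it with $Rj_{\ast}\Z/p^n$. By (\ref{congruence}), the two pull-backs of the resulting complex to any Hecke correspondence coincide. Hence every $T\in\T$ acts on the associated spectral sequence, which in the limit over $K_p$ reads:
\begin{equation*}
E_1^{1-a,\,b}=A^b(a)^{\oplus\binom{d+1}{a}}\Longrightarrow H^{1-a+b}(X_{K^p},\Z/p^n)\otimes\cO_C\qquad(1\leq a\leq d+1).
\end{equation*}

By Lemma \ref{concentration}(3), only the row $b=d$ survives. So we may assume $0\leq i\leq d$, and then $H^i(X_{K^p},\Z/p^n)\otimes\cO_C$ is almost a Hecke-equivariant subquotient of a finite sum of copies of $A^d(a)$, with $a=d+1-i$.

Choose $\varepsilon\in\cO_C$ with $|p|<|\varepsilon|^2<1$. Then $x\otimes\varepsilon$ is represented by finitely many classes coming from $H^d(|Y_K^{\ad}|,(L^+)^{-a})$, for a single level $K$. Put $k=aN+1$. If $T^{\vee}$ annihilates $S_k(K)$, Lemma \ref{kill} gives $Tx\otimes\varepsilon^2=0$. Since $\cO_C$ is flat over $\Z_p$, the annihilator of $Tx\otimes 1$ in $\cO_C$ is generated by the order of $Tx$. As $p$ does not divide $\varepsilon^2$, we get $Tx=0$. $\blacksquare$

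\section{Comparing Hecke eigensystems}

\subsection{Restriction to the Gauss fiber}

We return to the sections $\sigma_i$ of Proposition \ref{hasse}. At any level $K$ at which they are defined, let $\Sigma_K$ be the preimage under $\phi$ of the Gauss point $\eta$ of $\mathbb{P}^{d,\ad}$. This is a finite set of rank one points of $X_K^{\ad}$. Its points lie over generic points of $X_{K,C}$, and it meets every connected component.

For a homogeneous polynomial $Q$ over $C$, let $|Q|$ be the largest absolute value of its coefficients. A rank one point lies in $\Sigma_K$ if and only if, at that point:
\begin{equation}
|Q(\sigma_0,\dots,\sigma_d)|=|Q|\quad\text{for all }Q.  \label{gauss}
\end{equation}
By Proposition \ref{hasse}(2), this condition does not change when the $\sigma_i$ are replaced by the $g^{\ast}\sigma_i$. So the system of sets $\Sigma_K$ is stable under $G(\A_f^p)$.

It follows that $\|f\|:=\max_{x\in\Sigma_K}|f(x)|$ is a norm on each space of automorphic forms over $C$, and that every $T\in\T$ has operator norm at most $1$. These spaces and their Hecke operators are defined over a finite extension of $\Q_p$. Hence $\T$ acts on each of them through a finite $\Z_p$-algebra, and conditions (c) and (d) of Theorem \ref{main} say that $\m$ occurs in one of these spaces.

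\begin{proposition}
\label{growth}Suppose that $\m$ occurs in $H^0(Y_K,\cE_{\nu})$, and let $\lambda$ be dominant. After shrinking $K_p$, there is an integer $l_0\geq 1$ such that for all $l\geq 0$:
\begin{equation*}
\dim H^0\left(Y_K,\cE_{\nu}\otimes\cE_{\lambda}\otimes\omega^{N(l_0+l)}(-D)\right)_{\m}\geq\binom{l+d}{d}.
\end{equation*}
\end{proposition}

\textbf{Proof.} We work over $C$, at a level where the $\sigma_i$ are defined. Let $f\in H^0(Y_K,\cE_{\nu})_{\m}$ be non-zero. Choose a point $x_{\infty}$ of the tower, above $\Sigma_K$, with $|f(x_{\infty})|=\|f\|$. Choose a Hodge-Tate section $t$ of $\cE_{\lambda}$ with $|t(x_{\infty})|=1$. By Lemma \ref{approx}, after shrinking $K_p$ we have for each $x\in\Sigma_K$ a vector $t_x$ in the completed fiber of $\cE_{\lambda}$ at $x$, such that $|t_x-t|<1$ above $x$.

Let $\mathcal{G}$ be the direct image of $\cE_{\lambda}(-D)$ under the generically finite map $Y_K\rightarrow\mathbb{P}^d$. Its completed fiber at $\eta$ is the direct sum of the completed fibers of $\cE_{\lambda}$ at the points of $\Sigma_K$. The rational sections of $\mathcal{G}$ are dense in this fiber. Each of them has the form $u/P$, where $u$ is a global section of some $\mathcal{G}(l_0)$ with $l_0\geq 1$, and $P$ is homogeneous of degree $l_0$ with $|P|=1$. We can therefore find such $P$ and
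\begin{equation*}
u\in H^0(Y_K,\cE_{\lambda}\otimes\omega^{Nl_0}(-D))\quad\text{with}\quad|u-P(\sigma)t|<1\text{ above }\Sigma_K.
\end{equation*}

Let $Q$ be homogeneous of degree $l$ with $|Q|=1$, and put $v=Q(\sigma)u$. Then $\|v\|\leq 1$, and $|v(x_{\infty})|=1$ by (\ref{gauss}). Hence $\|f\otimes v\|=\|f\|$. The section $t$ is Hecke invariant and the $\sigma_i$ are Hecke invariant modulo $p$, so $\|g^{\ast}v-v\|<1$ for all $g\in G(\A_f^p)$.

Let $W$ be the space of sections in the statement, before localization. Choose $T=\sum a_ig_iK^S$ acting on $W\oplus H^0(Y_K,\cE_{\nu})$ as the projection onto the $\m$-part. Then $Tf=f$, and so:
\begin{equation*}
\|T(f\otimes v)-f\otimes v\|=\left\|\sum a_i\,g_i^{\ast}f\otimes(g_i^{\ast}v-v)\right\|<\|f\|=\|f\otimes v\|.
\end{equation*}
In particular $T(f\otimes v)\neq 0$. The linear map $Q\mapsto T(f\otimes Q(\sigma)u)$, from the homogeneous polynomials of degree $l$ to $W_{\m}$, is therefore injective. $\blacksquare$

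\subsection{Non-vanishing of the Euler characteristic}

\begin{lemma}
\label{boundary}Fix $K$ and a regular dominant weight $\lambda$. As $k\rightarrow\infty$:
\begin{equation*}
\sum\nolimits_{i\neq d}\dim H^i(X_K,V_{\lambda+k\delta})\in O(k^{d-1}).
\end{equation*}
\end{lemma}

\textbf{Proof.} For a regular highest weight, the cohomology vanishes in degrees $i<d$ (\cite{LS}, Corollary 5.6). By Poincar\'{e} duality, the compactly supported cohomology vanishes in degrees $i>d$. So for $i>d$ the group $H^i$ injects into the cohomology of the Borel-Serre boundary.

The boundary has finitely many strata. Consider the stratum of a proper rational parabolic subgroup, with Levi subgroup $L$ and nilradical $\mathfrak{n}$. The dimension of its cohomology is at most a constant times $\dim H^{\ast}(\mathfrak{n},V_{\lambda+k\delta})$. By Kostant's theorem, this last space is a sum of irreducible representations of $L$ with highest weights $w(\lambda+k\delta+\rho)-\rho$, for a fixed set of Weyl elements $w$.

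By Weyl's formula, the dimension of such a representation is a polynomial in $k$. Its degree is the number of pairs of roots $\pm\alpha$ of $w^{-1}Lw$ with $\langle\delta,\alpha^{\vee}\rangle\neq 0$. The group $G$ has exactly $d$ such pairs. Their root groups generate the simple factors of $G^{\mathrm{der}}_{\Qb}$ on which the Hodge cocharacter acts non-trivially. If the degree were $d$, then $L$ would contain these normal factors. Being defined over $\Q$, it would contain their Galois conjugates, and hence all of $G^{\mathrm{der}}$ by the axioms of a Shimura datum. This is impossible, so the degree is at most $d-1$. $\blacksquare$

\begin{proposition}
\label{positive}Suppose that $\m$ occurs in a space of holomorphic automorphic forms of tame level $K^p$. Then for every open pro-$p$ subgroup $K_p$ we have $(-1)^d\chi_K(\m)>0$ and $H^d(X_K,\F_p)_{\m}\neq 0$.
\end{proposition}

\textbf{Proof.} Let $\nu$ be the weight of the given space. Choose $\lambda$ so regular that, in the decomposition $\cE_{\nu}\otimes\cE_{\lambda}=\bigoplus\cE_{\lambda'}$, every $\lambda'$ is regular and dominant. Let $K'=K^pK_p'\subset K$ be a level given by Proposition \ref{growth}, and put:
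\begin{equation*}
V(l):=\bigoplus\nolimits_{\lambda'}V_{\lambda'+(N(l_0+l)-1)\delta}.
\end{equation*}
By (\ref{hodge}) and Proposition \ref{growth}, $\dim H^d(X_{K'},V(l))_{\m}\geq\binom{l+d}{d}$. Lemmas \ref{euler}(1) and \ref{boundary} now give:
\begin{equation*}
\dim V(l)\cdot(-1)^d\chi_{K'}(\m)\geq\binom{l+d}{d}-O(l^{d-1}).
\end{equation*}
The right hand side is positive for large $l$, so $(-1)^d\chi_K(\m)>0$ by Lemma \ref{euler}(2). For the second assertion, apply Lemma \ref{euler}(1) to the representation of $K_p$ induced from the representation $V(l)$ of $K_p'$. $\blacksquare$

\subsection{Comparison of Lefschetz numbers}

\begin{proposition}
\label{trace}There is a constant $c\neq 0$, independent of $\m$, such that $\chi_K(\m)=c\cdot\dim M^{\alg}_{\m}$ for all $\m$.
\end{proposition}

\textbf{Proof.} We use Tamagawa measures, with local factors chosen compatibly on inner forms. For a semisimple element $\gamma$, let $H_{\gamma}$ be its connected centralizer, and let $O_{\gamma}$ be the orbital integral over $H_{\gamma}\backslash G$. We write $\tau$ for Tamagawa numbers and $e$ for Kottwitz signs.

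\textit{The function at $p$.} Let $A$ be the maximal $\Q_p$-split central torus of $G$, which is the same for $I$. By \cite{Ko88}, Theorem 2, the Euler-Poincar\'{e} function on $G(\Q_p)/A(\Q_p)$ has the following semisimple orbital integrals. They vanish at non-elliptic elements. They equal $1$ at elliptic elements $\gamma$, when $H_{\gamma}/A$ is given its Euler-Poincar\'{e} measure. In particular the function is non-zero at $1$.

Let $\varphi_G$ be the pull-back of this function to $G(\Q_p)$, multiplied by the characteristic function of the topologically unipotent elements. Then $\varphi_G\in C_c^{\infty}(G(\Q_p))$ and $\varphi_G(1)\neq 0$. Define $\varphi_I$ in the same way. For $T\in\T$, let $\mathcal{L}_G(T)$ be the alternating trace of $\varphi_G\otimes T$ on $H^{\ast}(X_{K^p},\Qb)$. Let $\mathcal{L}_I(T)$ be the trace of $\varphi_I\otimes T$ on the locally constant functions on $I(\Q)\backslash I(\A_f)/K^p$. We claim that $\mathcal{L}_G$ is a non-zero constant multiple of $\mathcal{L}_I$.

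\textit{The geometric side.} Let $f$ be the function on $G(\A_f)$ defined by $\varphi_G\otimes T$ and the level $K_S^p$. The Lefschetz formula (\cite{GKM}, Theorem 7.14.B and 7.17) writes $\mathcal{L}_G(T)$ as a sum over Levi subgroups $L$ of $G$. The term for $L$ is a linear combination of semisimple orbital integrals of the constant term $f_L$.

If $L\neq G$, no element of $L(\Q_p)$ that is regular in $G$ is elliptic in $G$. The orbital integrals of $(\varphi_G)_L$ thus vanish at all such elements, and hence everywhere by Harish-Chandra's density theorem. Only the term $L=G$ remains. Up to a positive constant depending on $\mathcal{D}$, it is:
\begin{equation}
\sum_{\gamma}\frac{\tau(H_{\gamma})}{[G_{\gamma}(\Q):H_{\gamma}(\Q)]}\cdot O_{\gamma,\infty}\cdot O_{\gamma}(f),\qquad O_{\gamma,\infty}:=\frac{(-1)^{q(H_{\gamma})}\,n(H_{\gamma})}{v(H_{\gamma})}.  \label{elliptic}
\end{equation}
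Here $\gamma$ runs over the semisimple conjugacy classes of $G(\Q)$ that are elliptic over $\R$. For a real group $H$ with an elliptic maximal torus $T_{\infty}$, the integer $2q(H)$ is the dimension of the symmetric space of its derived group, and $n(H)$ is the cardinality of $\ker(H^1(\R,T_{\infty})\rightarrow H^1(\R,H))$. The number $v(H)$ is the volume, modulo the connected split center, of the inner form of $H$ that is compact modulo center.

The trace formula for compact quotients gives the same expression (\ref{elliptic}) for $\mathcal{L}_I(T)$, with $q=0$ and $n=1$.

\textit{Stabilization.} We apply the pre-stabilization of the elliptic terms (\cite{Ko86}, Section 9; cf. \cite{La99} and \cite{La04} when the derived group is not simply connected). It rewrites (\ref{elliptic}) as:
\begin{equation}
\tau(G)\sum_{\gamma_0}b(\gamma_0)\sum_{\kappa\in\mathfrak{K}(\gamma_0)}\epsilon(\gamma_0,\kappa)\prod_vO_v^{\kappa}(\gamma_0),\qquad O_v^{\kappa}(\gamma_0):=\sum_{x\in\mathfrak{D}_v}\kappa(x)\,e(H_{\gamma_x})\,O_{\gamma_x,v}.  \label{prestable}
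\end{equation}
The notation is as follows.

\begin{itemize}
\item $\gamma_0$ runs over the elliptic semisimple stable classes of the quasi-split inner form, and $b(\gamma_0)$ is a positive number depending only on $\gamma_0$.

\item $\mathfrak{K}(\gamma_0)$ is the group of Galois invariant elements of $Z(\widehat{H}_{\gamma_0})/Z(\widehat{G})$ whose image in $H^1(\Q,Z(\widehat{G}))$ is locally trivial. The factor $\epsilon(\gamma_0,\kappa)$ is a root of unity, equal to $1$ for $\kappa=1$.

\item If $\gamma_0$ transfers to an element $\gamma$ of $G(\Q_v)$, then $\mathfrak{D}_v=\ker(H^1(\Q_v,H_{\gamma})\rightarrow H^1(\Q_v,G))$, the element $\gamma_x$ is the stable conjugate of $\gamma$ given by $x$, and $O_{\gamma_x,v}$ is the factor at $v$ of $O_{\gamma_x,\infty}O_{\gamma_x}(f)$. If $\gamma_0$ does not transfer, $O_v^{\kappa}(\gamma_0)=0$.
\end{itemize}

Only the classes $\gamma_0$ that are elliptic at $p$ and $\infty$, and topologically unipotent at $p$, contribute. They transfer to every inner form at these two places (\cite{Ko86}, Section 10). We compare the local factors for $G$ and $I$.

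At $p$, the set $\mathfrak{D}_p$ is an abelian group. By Kottwitz's duality its character group is a subgroup of the local Galois invariants of $Z(\widehat{H}_{\gamma_0})/Z(\widehat{G})$, which form a finite group by ellipticity. This subgroup is the same for $G$ and $I$, and it contains $\mathfrak{K}(\gamma_0)$. By \cite{Ko88}, Theorem 1, the Euler-Poincar\'{e} measures of inner forms are compatible up to the signs $e$. So $e(H_{\gamma_x})O_{\gamma_x,p}$ depends only on $\gamma_0$, and not on $x$ or on the inner form. Therefore $O_p^{\kappa}=0$ for $\kappa\neq 1$, and $O_p^1$ is the same for $G$ and $I$.

At infinity, $e(H_{\gamma_x})(-1)^{q(H_{\gamma_x})}$ and $v(H_{\gamma_x})$ depend only on $\gamma_0$. Moreover $\sum_xn(H_{\gamma_x})=n(G)$, because $H^1(\R,T_{\infty})\rightarrow H^1(\R,H_{\gamma})$ is surjective (\cite{Ko86}, 10.2) and its fiber over $x$ has $n(H_{\gamma_x})$ elements. So $O^1_{\infty}$ for $G$ is $n(G)$ times $O^1_{\infty}$ for $I$.

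At all other places the groups and the functions coincide. By (\ref{prestable}), the claim follows.

\textit{Conclusion.} Both $\mathcal{L}_G$ and $\mathcal{L}_I$ are finite linear combinations of homomorphisms $\T\rightarrow\Qb$. Distinct homomorphisms are linearly independent, so the two families of coefficients are proportional. Add the coefficients of the homomorphisms that reduce to $\m$. By Lemma \ref{euler}(3), the two sums are $\varphi_G(1)\vol(K_p)\chi_K(\m)$ and $\varphi_I(1)\vol(U_p)\dim M^{\alg}_{\m}$. Since $\varphi_G(1)$ and $\varphi_I(1)$ are non-zero, the proposition follows. $\blacksquare$

\subsection{The correspondence}

\textbf{Proof of Theorem \ref{main}.} Summing Proposition \ref{trace} over all $\m$ determines $c$ and gives (\ref{proportion}). The same proposition shows that (e) is equivalent to $\chi_K(\m)\neq 0$, so (e) implies (a). It is clear that (d) implies (c) and that (b) implies (a). By Proposition \ref{positive}, (c) implies (b) and (e).

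Assume (a). By the Hochschild-Serre spectral sequence, some $H^i(X_{K^p},\F_p)$ has non-zero localization at $\m$, and so it contains a class $x$ with annihilator $\m$. By Theorem \ref{lifting}, $\m^{\vee}$ contains the annihilator of some space $S_k(K^pK_p')$. Thus:
\begin{equation*}
\text{(a) for }\m\Longrightarrow\text{(d) for }\m^{\vee}.
\end{equation*}
Hence (a) for $\m$ gives (e) for $\m^{\vee}$, and so (e) for $\m$ by (\ref{selfdual}). In the same way, (e) for $\m$ gives (e) for $\m^{\vee}$, then (a) for $\m^{\vee}$, and finally (d) for $\m$. All five conditions are therefore equivalent. $\blacksquare$

\begin{remark}
No new eigensystems appear with other coefficients. For any compact open $K_p$ and any smooth finite dimensional $\F_p$-representation of $K_p$, the Hochschild-Serre spectral sequence reduces to trivial coefficients at a pro-$p$ level. Compactly supported cohomology has the same eigensystems, by Poincar\'{e} duality and (\ref{selfdual}).
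\end{remark}

\begin{corollary}
\label{JL}Let $(G',\mathcal{D}')$ be a second Shimura datum, where $G'$ is an inner twist of $G$ by a class that is trivial away from $p$ and $\infty$. At tame level $K^p$ and any pro-$p$ levels at $p$, the two Shimura varieties have the same eigensystems in their cohomology with $\F_p$-coefficients, and their localized Euler characteristics are proportional.
\end{corollary}

\textbf{Proof.} The same group $I$ serves for both data in Theorem \ref{main}. $\blacksquare$

\subsection{The number of Hecke eigensystems}

Fix a level $K=\prod K_{\ell}$ such that $K^p$ is neat for all large $p$. Let $\mathcal{N}$ be the number of homomorphisms $\T\rightarrow\overline{\F}_p$ whose kernel satisfies the conditions of Theorem \ref{main} for the tame level $K^p$.

\begin{theorem}
\label{count}Let $B$ be a Borel subgroup of $G$ over $\overline{\Q}$. Then $\mathcal{N}\in O(p^{\dim B})$ as $p\rightarrow\infty$.
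\end{theorem}

\textbf{Proof.} For large $p$ the subgroup $K_p$ is hyperspecial. Let $P$ be a pro-$p$ Sylow subgroup of it. By condition (b), $\mathcal{N}\leq\dim H^d(X_{K^pP},\F_p)$. The space $X_K(\mathbb{C})$ has the homotopy type of a fixed finite complex, and $X_{K^pP}$ covers it with degree
\begin{equation*}
[K_p:P]=\#G(\F_p)/p^{\dim G-\dim B}\in O(p^{\dim B}).
\end{equation*}
Counting cells gives the bound. $\blacksquare$

\bigskip

For the groups $GU(r,s)$ of \cite{Re}, with $r+s=g$ and $rs>0$, the main theorem of that paper and condition (e) show that our $\mathcal{N}$ bounds the number counted there. The exponent $g^2+g+1-rs$ can thus be replaced by $g(g+1)/2+1$, which does not depend on the signature. For explicit estimates in the PEL case, cf. \cite{TY}.

\end{document}
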